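\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\g}{\mathsf{g}}
\newcommand{\Df}{\mathsf{D}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\We}{\mathrm{We}}
\newcommand{\bE}{{\p^*E}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{The logarithmic spring law for a bouncing drop}
\author{Claude}
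\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A liquid drop that slowly hits a non-wetting wall is predicted to rebound like a mass on a spring whose stiffness vanishes logarithmically with the impact speed. We prove this law for the three-dimensional free-boundary Euler equation with surface tension, and for the Navier--Stokes equation with small viscosity. As the Weber number $\We$ tends to zero, the center of mass follows half a sine wave, the contact time is asymptotic to $\pi\sqrt{\log(1/\We)/6}$, and the coefficient of restitution tends to one, with an explicit rate. This holds for every dissipative weak solution, without assumptions of symmetry, smoothness or irrotationality, and such solutions exist globally. We also treat weak gravity, and we show that for any fixed viscosity the coefficient of restitution is asymptotically at least $\sqrt{2/3}$. The proof bounds the force of the wall from both sides by means of the isoperimetric inequality and a commutator estimate for the perimeter.
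\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Consider a drop of incompressible liquid with velocity $u$, occupying a region $E(t)\subset\R^3$ above a rigid, perfectly \emph{non-wetting} wall $\{x_3=0\}$:
\begin{equation}\label{eq:drop}
\begin{cases}
\p_tu+u\cdot\nab u+\nab p=\nu\Delta u-\g e_3,\qquad \dv u=0 &\text{in } E(t)\subset\{x_3>0\},\\
(pI-2\nu\nab^{\mathrm{sym}}u)n=(\kappa+\lambda)n,\qquad V=u\cdot n &\text{on }\p E(t),\\
\lambda\ge0,\qquad \lambda x_3=0&\text{on }\p E(t).
\end{cases}
\end{equation}
Here $n,\kappa,V$ are the outer normal, the sum of the principal curvatures and the normal velocity of the boundary, and $\lambda$ is the pressure exerted by the wall. The last line says that the wall can only push, and only where it is touched. The whole boundary carries the same surface tension, which corresponds to a contact angle of $180^\circ$. We choose units in which the density and the surface tension equal one and the volume is $M\coloneq4\pi/3$. Then $\nu\ge0$ is the \emph{Ohnesorge number} and $\g\ge 0$ is the \emph{Bond number}.

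We are interested in the slow impact of a round drop,
\begin{equation}\label{eq:ball}
E(0)=B\coloneq B(e_3,1),\qquad u(0)=-\vep e_3,\qquad 0<\vep\ll1,
\end{equation}
for which the \emph{Weber number} is $\We=\vep^2$. Let $b(t)$ be the center of mass and $\delta(t)\coloneq1-b_3(t)$ the \emph{compression}. An impact is usually described by two numbers. The \emph{contact time} $T_c$ is the time that the center of mass takes to return to its initial height. The \emph{coefficient of restitution} $\mathsf e$ is the ratio of outgoing to incoming speed; for $\g=0$ we take $\mathsf e\coloneq\vep^{-1}\lim_{t\to\infty}\dot b_3(t)$. Our aim is to determine both from \eqref{eq:drop} as $\vep\to0$.

\subsection{The quasi-static limit}\label{ssec:formal}
The expected answer comes from the following formal argument, in which $\g=0$. Suppose that at each instant the drop has the static shape of a drop pressed on the wall by a force $F$. The pressure inside is close to $2$, so the contact region is a disc of radius $a$ with $2\pi a^2\approx F$. At a distance $r\in(a,1)$ from the bottom point, the inward displacement of the surface is nearly harmonic, and is close to $\frac{F}{2\pi}\log\frac1r$. Hence $\delta\approx\frac F{4\pi}\log\frac1F$. During the impact, $F$ is of order $\vep$ up to logarithms. With
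\begin{equation}\label{eq:params}
L\coloneq\log\frac1\vep,\qquad k\coloneq\frac{4\pi}{L},\qquad \omega\coloneq\sqrt{\frac kM}=\sqrt{\frac3L},
\end{equation}
Newton's law therefore becomes the \emph{logarithmic spring law}
\begin{equation}\label{eq:spring}
M\ddot\delta=-k\delta_+,\qquad \delta(0)=0,\quad\dot\delta(0)=\vep .
\end{equation}
It predicts $T_c=\pi/\omega$ and $\mathsf e=1$.

This argument assumes that no energy goes into capillary waves, jets or satellite drops. Yet the collision is slower than the free oscillations of the drop only by a factor $\sqrt L$, and the Euler equation has no mechanism that damps those oscillations. Moreover, the contact region starts as a point and expands with infinite initial speed, so the impact is outside the classical well-posedness theory from the first instant.

\subsection{Prior work}
Richard, Clanet and Qu\'er\'e \cite{RCQ} measured a contact time that is independent of the impact speed for fast impacts. Okumura \emph{et al.} \cite{OCRQC} observed that it increases for slow ones. The logarithmic static response of a drop goes back to Morse and Witten \cite{MW}. The asymptotic formula $T_c\sim\pi/\omega$ was obtained by Gopinath \cite[eq.~(4)]{Gop} from a singular perturbation analysis of a linearized model, following his work with Koch \cite{GK}. Chevy, Chepelianskii, Qu\'er\'e and Rapha\"el \cite{CCQR} and Mol\'a\v cek and Bush \cite{MB} developed quasi-static theories of the impact; see \cite{AK} for a recent refinement. Gabbard \emph{et al.} \cite{Gab} studied slow impacts by experiment and simulation, and found a coefficient of restitution near one when viscosity and gravity are weak. The theories in these works are formal.

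On the mathematical side, smooth solutions without a wall exist locally in time \cite{CS}, and their limit for large surface tension is studied in \cite{DE}. For two viscous fluids, varifold solutions exist globally \cite{Abe} and satisfy weak--strong uniqueness \cite{FH}. That principle does not help here, since there is no smooth solution to compare with. Rebound has been analyzed for viscoelastic solids \cite{CGK} and for reduced models of elastic bodies in a fluid \cite{GSST}. We know of no earlier derivation of \eqref{eq:spring} from \eqref{eq:drop}, nor of a proof that $\mathsf e>0$.

\subsection{Informal statement of main results}
We work with \emph{dissipative solutions} (Definition \ref{def:sol}). This class contains the classical solutions of \eqref{eq:drop}, and it allows changes of topology and loss of energy. Such solutions exist for all time (Proposition \ref{prop:exist}), but they are not known to be unique. Our results hold for all of them. The departure from quasi-static motion is measured by the \emph{modulated energy}
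\begin{equation}\label{eq:ME}
\mathsf H(t)\coloneq\frac12\int_{E(t)}|u-\dot b|^2+\Big|P(E(t))-4\pi-\frac k2\delta_+^2\Big|,
\end{equation}
where $P$ denotes perimeter.

\begin{thm}[Informal]\label{thm:informal}
Let $\g=0$ and $0\le\nu\le\We^{1/4}$. As $\We\to0$, every dissipative solution with data \eqref{eq:ball} follows the law \eqref{eq:spring}. In particular,
\[
T_c=\pi\sqrt{\frac{\log(1/\We)}{6}}\,\big(1+o(1)\big),\qquad \mathsf e=1-o(1),\qquad \operatorname*{ess\,sup}_{t\ge0}\frac{\mathsf H(t)}{\We}=o(1),
\]
and each $o(1)$ is $O\big(\sqrt{\log L/L}\big)$.
\end{thm}

The precise statement is Theorem \ref{thm:main}, which also allows perturbations of the data. Theorem \ref{thm:grav} treats gravity of the size that competes with the spring. It confirms the formal prediction \cite[eq.~(8)]{Gop} for the resulting increase of $T_c$.

\begin{remark}
For fixed $\nu>0$ our result is weaker. Theorem \ref{thm:visc} shows that the drop still rebounds, with $\mathsf e\ge\sqrt{2/3}-o(1)$ and with $T_c$ of order $\sqrt L$. We do not know whether $\mathsf e\to1$ in that regime.
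\end{remark}

\begin{remark}
Contact is defined through the center of mass, as in \cite{Gop}. We do not exclude that a vanishing fraction of the liquid stays on the wall, and we do not claim that our rate is optimal.
\end{remark}

\subsection{Method of proof}
Let $F=-M\ddot\delta$ be the total force of the wall, and let $\Df=P(E)-4\pi$ be the isoperimetric deficit. We prove that, after integration in time and up to small errors,
\begin{equation}\label{eq:sandwich}
k\delta_+\le F\le\sqrt{2k\Df}.
\end{equation}
The energy inequality gives $\Df\le\frac M2(\vep^2-\dot\delta^2)$. The two resulting differential inequalities for $\delta$ have only one solution, that of \eqref{eq:spring}. So we never need to know the shape of the drop or of the contact region.

Both bounds come from testing the momentum equation with a divergence-free field $\Theta$ that moves with the drop. The quantity $\int_Eu\cdot\Theta$ serves as a corrector to the total momentum, and it is negligible if $\Theta$ is small in $L^2(E)$. For the lower bound we use a field $Y$ that dents the sphere with a logarithmic profile. The first variation of the perimeter along $Y$ is at least about $k\delta$. It is also at most about $\sqrt{2k\Df}$, as one sees by applying the isoperimetric inequality to a deformed copy of the drop.

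The main difficulty is that $Y$ only detects the force applied within a distance of about $\sqrt\vep$ from the bottom point, while a weak solution might push on the wall elsewhere through thin filaments. We therefore add a second field $X$, a localized version of Hill's spherical vortex. It is \emph{tangent to the sphere}, and on the wall it is bounded below in the region that $Y$ misses. Because of the tangency, the first variation along $X$ is quadratic in the deformation rather than linear. This is the content of the commutator estimate in Proposition \ref{prop:comm}.

Estimates that bound the variation of a modulated energy along a transport by the energy itself are known for Coulomb and Riesz systems \cite{Ser} and, with the tilt excess as the energy, for curves and interfaces \cite{JS,FH}. Our geometric input is the stability theorem of Fusco and Julin \cite{FJ}. The notion of solution adapts the energy-variational formulation of \cite{Las,EL}. In the existence proof, the force of a confining potential is absorbed by its own energy. This is an elementary case of an inequality used in \cite[Lemma 3.2]{BCGM} and \cite[Lemma 2.3]{RS}.

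\subsection{Organization of article}
Section \ref{sec:geom} collects estimates for sets of small deficit. Section \ref{sec:var} constructs the two vector fields and estimates the corresponding first variations. Section \ref{sec:sol} defines dissipative solutions. Section \ref{sec:main} states and proves the main theorem, and Section \ref{sec:ext} deals with gravity and with fixed viscosity. Existence is proved in Appendix \ref{sec:app}.

\subsection{Notation}
We write $x=(x',x_3)$ and $r=|x'|$. For a set $E$ of finite perimeter, $\bE$ is the reduced boundary and $n$ the outer normal. Integrals over $\bE$ are with respect to $\mathcal H^2$. For a divergence-free field $\phi$, the first variation of the perimeter is
\[
P'(E)[\phi]=-\int_{\bE}n\cdot(n\cdot\nab)\phi .
\]
By $\|\nab\phi\|_\infty$ we mean the supremum of the operator norm. We write $f\lesssim g$ or $f=O(g)$ for $|f|\le Cg$. The constant $C$ may depend on the fixed parameters $K,\Lambda$ introduced below but not on $\vep$, and $\vep$ is always assumed small in terms of these parameters.

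\section{The isoperimetric deficit and nearly spherical sets}\label{sec:geom}

Fix $K\ge1$. Let $\Ac$ be the class of sets $E$ of finite perimeter such that
\[
|E|=M,\qquad \int_E(x-e_3)=0,\qquad\int_E|x|^2\le K,\qquad \Df(E)\coloneq P(E)-4\pi\le K\vep^2 .
\]
We compare them with the ball $B$ from \eqref{eq:ball}, using
\[
\rho\coloneq|x-e_3|,\qquad d\coloneq\rho-1,\qquad\xi\coloneq\nab\rho,\qquad m\coloneq n-\xi\quad\text{on }\bE.
\]
Note that $1-n\cdot\xi=-m\cdot\xi=\frac12|m|^2$. We need the following part of \cite[Theorem 1.1]{FJ}.

\begin{prop}\label{prop:FJ}
There is an absolute constant $C$ such that every set $E\subset\R^3$ of finite perimeter with $|E|=M$ admits a point $c$ for which $\int_{\bE}\big|n-\frac{x-c}{|x-c|}\big|^2\le C\,\Df(E)$.
\end{prop}

\begin{lemma}\label{lem:tilt}
For $E\in\Ac$,
\[
\int_{\bE}\big(|m|^2+\min\{1,d^2\}\big)+\int_{E\triangle B}\min\{1,|d|\}\lesssim\vep^2,\qquad |E\triangle B|\lesssim\vep .
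\]
\end{lemma}

\begin{proof}
Define $B_c,\rho_c,d_c,\xi_c$ as above with center $c$ in place of $e_3$. If $f$ is bounded, Lipschitz, and $C^1$ away from $c$, the divergence theorem gives
\begin{equation}\label{eq:compare}
\int_{\bE}f-\int_{\p B_c}f=\frac12\int_{\bE}f|n-\xi_c|^2+\int(\indic_E-\indic_{B_c})\dv(f\xi_c).
\end{equation}
Take $f=1$. Since $\dv\xi_c=2/\rho_c$ and $|E|=|B_c|$, we get
\[
\frac12\int_{\bE}|n-\xi_c|^2=\Df(E)+2\int_{E\triangle B_c}\Big|1-\frac1{\rho_c}\Big| .
\]
Suppose that the left side is $O(\vep^2)$. Then so is $\int_{E\triangle B_c}\min\{1,|d_c|\}$, and splitting at $|d_c|=\vep$ gives $|E\triangle B_c|\lesssim\vep$. For $f=d_c^2/(1+d_c^2)$ we have $|\dv(f\xi_c)|\lesssim|1-1/\rho_c|$, so \eqref{eq:compare} gives $\int_{\bE}\min\{1,d_c^2\}\lesssim\vep^2$. Thus all the assertions hold with center $c$, and it suffices to prove $\int_\bE|m|^2\lesssim\vep^2$.

Let $c$ be the point given by Proposition \ref{prop:FJ}. The ball $B_c$ contains most of $E$, so $|c|\lesssim1$ by the moment bound. By Cauchy--Schwarz,
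\[
M|e_3-c|=\Big|\int(\indic_E-\indic_{B_c})(x-c)\Big|\lesssim|E\triangle B_c|+|E\cap\{d_c>1\}|^{1/2}\lesssim\vep .
\]
Hence $|\xi-\xi_c|\lesssim\vep$ on $\{|d_c|\le\frac12\}$. The rest of $\bE$ has area $O(\vep^2)$, and the claim follows.
\end{proof}

We next show that almost all of the boundary lies in a very thin shell. Given $a>0$, write $\jx\coloneq(|x|^2+a^2)^{1/2}$.

\begin{lemma}\label{lem:shell}
There is a constant $C_0$ such that, with $h\coloneq C_0\vep L$, every $E\in\Ac$ satisfies
\begin{equation}\label{eq:shell}
\mathcal H^2(\bE\cap\{|d|>h\})+|E\cap\{d>h\}|\lesssim\vep^2 .
\end{equation}
Moreover, $\int_{\bE}\jx^{-6}\lesssim a^{-4}$ for $\vep\le a\le1$.
\end{lemma}

\begin{proof}
Let $0\le\zeta\le1$ be a smooth function of $d$, equal to one for $|d|\le\frac14$ and supported in $\{|d|<\frac12\}$. For $0<t<\frac14$, set
\[
S(t)\coloneq\int_{\bE\cap\{d>t\}}\zeta\rho^{-2},\qquad \Sigma_t\coloneq\{z\in\mathbb S^2:e_3+(1+t)z\in E\},\qquad A(t)\coloneq\mathcal H^2(\Sigma_t).
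\]
Apply the divergence theorem to $\zeta\rho^{-2}\xi$ on $E\cap\{d>t\}$. Since $\dv(\rho^{-2}\xi)=0$, Lemma \ref{lem:tilt} gives $|A(t)-S(t)|\lesssim\vep^2$ for a.e.\ $t$. The same lemma gives $S(t)\lesssim\vep^2/t^2$. So $S(t),A(t)\le1$ for $t\ge C_1\vep$ if $C_1$ is large. For such $t$, the isoperimetric inequality on the sphere yields $P(\Sigma_t)\ge A(t)^{1/2}$. By the coarea formula and the monotonicity of $S$,
\[
\sigma\big(S(t+\sigma)-C\vep^2\big)_+^{1/2}\le\int_t^{t+\sigma}P(\Sigma_{t'})\,dt'=\int_{\bE\cap\{t<d<t+\sigma\}}\frac{|n-(n\cdot\xi)\xi|}{\rho}\le C\vep\, S(t)^{1/2}.
\]
Take $\sigma=C_1\vep$, with $C_1$ large enough that this reads $S(t+\sigma)\le e^{-1}S(t)+C\vep^2$. After $\lceil2L\rceil$ steps we reach $S(h)\lesssim\vep^2$. Then also $A(t)\lesssim\vep^2$ for a.e.\ $t\in(h,\frac14)$. Lemma \ref{lem:tilt} covers the region $\{d\ge\frac14\}$, so \eqref{eq:shell} is proved on $\{d>h\}$. On $\{d<-h\}$, repeat the argument with the complement of $E$ and with $-d$.

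Finally, let $a\le R\le\frac14$. Applying \eqref{eq:compare} to a cutoff function of $B(0,R)$ gives $\mathcal H^2(\bE\cap B(0,R))\lesssim R^2+\vep^2\lesssim R^2$. For larger $R$ this bound is trivial. Summing over dyadic $R$ proves the last assertion.
\end{proof}

\section{The first variation of the perimeter and commutators}\label{sec:var}

\subsection{A logarithmic vector field}
Let $\vep^{1/2}\le a\le\vep^{1/4}$. Fix a smooth radial probability density $\mu$ on $\R^2$ supported in $\{1\le r\le2\}$, and set $\mu_a\coloneq a^{-2}\mu(\cdot/a)$ and $U_a\coloneq-\log|\cdot|\ast\mu_a$. By Newton's theorem, $U_a$ is nonincreasing in $r$. It equals $\log\frac1r$ for $r\ge2a$, and it equals a constant $N_a=\log\frac1a+O(1)$ for $r\le a$.

Fix a smooth radial cutoff $0\le\zeta_0\le1$, equal to one for $r\le\frac18$ and supported in $\{r<\frac14\}$, and a smooth radial probability density $\zeta_1$ supported in $\{\frac18<r<\frac14\}$. Define
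\[
G\coloneq\frac1{N_a}\Big(\zeta_0U_a-\zeta_1\int_{\R^2}\zeta_0U_a\Big),\qquad \Gamma(x')\coloneq\frac{x'}{r^2}\int_0^rG(r')\,r'\,dr' .
\]
Then $|G|\le1$, $G=1$ for $r\le a$, $\int G=0$ and $\dv\Gamma=G$. Both $G$ and $\Gamma$ are smooth and supported in $\{r<\frac14\}$, where
\begin{equation}\label{eq:G}
\begin{gathered}
|G|+|\Gamma|+|\nab\Gamma|\lesssim\min\Big\{1,\frac1L\log\frac1r\Big\},\qquad|\nab^jG|\lesssim\frac1{L(r+a)^j}\quad(j=1,2),\\
-\Delta G=\frac{2\pi}{N_a}\mu_a+O(L^{-1}).
\end{gathered}
\end{equation}
Since $G=1+O(L^{-1})$ on the support of $\mu_a$, multiplying the last relation by $G$ gives
\begin{equation}\label{eq:Dir}
\int_{\R^2}|\nab G|^2=\frac{2\pi}{\log(1/a)}+O(L^{-2}).
\end{equation}
Fix $\theta\in C_c^\infty((-\frac34,\frac34);[0,1])$ equal to one on $[-\frac12,\frac12]$, and set
\[
Y_a(x)\coloneq\big(-\theta'(x_3)\Gamma(x'),\ \theta(x_3)G(x')\big).
\]
This field is divergence-free, and by \eqref{eq:G},
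\begin{equation}\label{eq:Ynorm}
\|Y_a\|_{L^2}\lesssim L^{-1},\qquad\|\nab Y_a\|_{L^2}\lesssim L^{-1/2},\qquad\|\nab Y_a\|_\infty\lesssim a^{-1}.
\end{equation}

\begin{lemma}\label{lem:Y}
Let $E\in\Ac$.
\begin{enumerate}
\item[(i)] With $k_a\coloneq2\pi/\log(1/a)+CL^{-2}$, we have $P'(E)[Y_a]\le\sqrt{2k_a\Df(E)}+C\vep^2$.
\item[(ii)] If $a=\sqrt\vep$ and $E\subset\{x_3\ge\delta\}$ with $|\delta|\le K\vep\sqrt L$, then $P'(E)[Y_a]\ge k\delta-C\vep/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field is supported in the cylinder $\{r<\frac14,\ |x_3|<\frac34\}$. There $\rho\ge\frac14$ and $\xi_3\le-1/\sqrt2$. On the part of the cylinder where $|x_3|\ge\frac12$ we have $|d|\ge\frac14$. By Lemma \ref{lem:tilt}, both the area of $\bE$ and the volume of $E\triangle B$ in that part are $O(\vep^2)$. Consequently,
\begin{equation}\label{eq:PY}
P'(E)[Y_a]=-\int_{\bE}\theta\,n_3\,n'\cdot\nab G+O(\vep^2).
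\end{equation}
For $E=B$ the error term is absent, and $P'(B)[Y_a]=2\int_{\p B}Y_a\cdot n=0$.

\smallskip
\textbf{Proof of (i).} For $\sigma>0$ below an absolute constant, $T(x)\coloneq x-\sigma\theta Ge_3$ is a diffeomorphism with Jacobian $1-\sigma\theta'G$. Since $\int_B\theta'G=-\int G=0$, we have $|T(E)|=M+O(\sigma\vep^2)$. The isoperimetric inequality then gives $P(T(E))\ge4\pi-C\sigma\vep^2$. On the other hand, $P(T(E))=\int_\bE|(\operatorname{cof}\nab T)n|$, and
\[
(\operatorname{cof}\nab T)n=\big((1-\sigma\theta'G)n'+\sigma\theta n_3\nab G,\ n_3\big).
\]
Using $\sqrt{1+z}\le1+z/2$ and \eqref{eq:PY}, we find
\[
4\pi\le P(E)-\sigma P'(E)[Y_a]+\frac{\sigma^2}2\int_{\bE}\theta^2n_3^2|\nab G|^2+C\sigma\vep^2 .
\]
In the cylinder, $n_3>0$ implies $|m|\ge1/\sqrt2$. So $\theta^2n_3^2\le\theta|n_3|\le-\theta n_3+C|m|^2$ there. The divergence theorem and \eqref{eq:Dir} give
\[
\int_{\bE}\theta^2n_3^2|\nab G|^2\le-\int_E\theta'|\nab G|^2+\frac{C\vep^2}{a^2}\le\int_{\R^2}|\nab G|^2+\frac{C\vep^2}{a^2}\le k_a .
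\]
Hence $P'(E)[Y_a]\le\Df(E)/\sigma+\sigma k_a/2+C\vep^2$. Choose $\sigma=\sqrt{2\Df(E)/k_a}\lesssim\vep\sqrt L$, or let $\sigma\to0$ if $\Df(E)=0$.

\smallskip
\textbf{Proof of (ii).} Write $-n_3n'=n'-\Pi(n)$ with $\Pi(n)\coloneq(1+n_3)n'$. Subtract from \eqref{eq:PY} the same identity for $B$, and apply the divergence theorem to the term containing $n'$:
\begin{equation}\label{eq:split}
P'(E)[Y_a]=\int(\indic_E-\indic_B)\,\theta\Delta G-\Big(\int_{\bE}\theta\,\Pi(n)\cdot\nab G-\int_{\p B}\theta\,\Pi(\xi)\cdot\nab G\Big)+O(\vep^2).
\end{equation}
In the cylinder, $|\xi'|\lesssim r$ and $1+\xi_3\lesssim r^2$, so $|\Pi(n)-\Pi(\xi)|\lesssim r|m|+|m|^2$. By \eqref{eq:G}, replacing $\Pi(n)$ by $\Pi(\xi)$ therefore costs $O(\vep/L+\vep^2/a)$. The function $f\coloneq\theta\,\Pi(\xi)\cdot\nab G$ satisfies $|f|+|\nab f|\lesssim1/L$. By \eqref{eq:compare}, the parenthesis in \eqref{eq:split} is $O(\vep/L)$.

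By \eqref{eq:G}, the first term of \eqref{eq:split} equals $\frac{2\pi}{N_a}\int(\indic_B-\indic_E)\theta\mu_a+O(\vep/L)$. For $r\le2a$, the lower boundary of $B$ is at height at most $4a^2=4\vep$, while $E$ lies above height $\delta$. Thus $\int(\indic_B-\indic_E)\theta\,dx_3\ge\delta-4\vep$ for such $r$. Since $2\pi/N_a=k+O(L^{-2})$, the claim follows.
\end{proof}

\subsection{A commutator estimate}
The next identity is the reason why fields tangent to the sphere have a small first variation.

\begin{lemma}\label{lem:identity}
Let $X$ be a smooth divergence-free field that is bounded with bounded gradient and vanishes near $e_3$. For $E\in\Ac$,
\begin{equation}\label{eq:identity}
-P'(E)[X]=\int_{\bE}\Big(m\cdot(m\cdot\nab)X+m\cdot\nab(X\cdot\xi)+\frac{2d}\rho X\cdot n\Big).
\end{equation}
\end{lemma}

\begin{proof}
The matrix $\nab\xi=\nab^2\rho$ is symmetric and annihilates $\xi$. Hence $X\cdot(m\cdot\nab)\xi=n\cdot(X\cdot\nab)\xi$, and
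\[
n\cdot(n\cdot\nab)X=m\cdot(m\cdot\nab)X+m\cdot\nab(X\cdot\xi)+n\cdot\big((\xi\cdot\nab)X-(X\cdot\nab)\xi\big).
\]
The commutator in the last term equals $\curl(X\times\xi)-\frac2\rho X$. Both $\curl(X\times\xi)$ and $X$ have zero flux through $\bE$. So the last term has the same integral as $(2-\frac2\rho)X\cdot n$.
\end{proof}

Set $\Omega\coloneq\frac12e_3\times x$. For any axisymmetric function $f$,
\begin{equation}\label{eq:curl3}
\curl(f\Omega)=fe_3+\nab f\times\Omega,\qquad e_3\cdot\curl(f\Omega)=f+\tfrac r2\p_rf .
\end{equation}
We apply this to functions built from
\[
w\coloneq\rho^2-1=|x|^2-2x_3,\qquad\Psi_a\coloneq\frac w{\jx^2}=1-\frac{2x_3+a^2}{\jx^2}.
\]
We have $|\nab^j(\Psi_a-1)|\lesssim\jx^{-1-j}$ for each $j\ge0$. If $|\delta|\le a^2/8$, then
\begin{equation}\label{eq:Psiwall}
\p_r\Psi_a\ge0\quad\text{and}\quad\Psi_a\ge\frac{r^2}{r^2+a^2}-\frac{2|\delta|}{a^2}\qquad\text{on }\{x_3=\delta\}.
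\end{equation}

\begin{prop}\label{prop:comm}
Let $a=\sqrt\vep L^3$ and $\ell=L^{-6}$. Fix a smooth function $\gamma$, equal to zero on $(-\infty,-2]$ and to one on $[-1,\infty)$, and set $X\coloneq\curl(\gamma(w/\ell)\Psi_a\Omega)$. For $E\in\Ac$,
\begin{equation}\label{eq:Xnorm}
\|X\|_{L^2(E)}\lesssim L^{-1},\qquad\|\nab X\|_{L^2}\lesssim a^{-1/2},\qquad\|\nab X\|_\infty\lesssim a^{-2},
\end{equation}
and
\begin{equation}\label{eq:comm}
|P'(E)[X]|\lesssim\frac{\vep^2L^2}{a^2}.
\end{equation}
If $|\delta|\le a^2/8$, then $X_3\ge\frac{r^2}{r^2+a^2}-\frac{2|\delta|}{a^2}$ on $\{x_3=\delta\}$.
\end{prop}

\begin{proof}
On the plane $\{x_3=\delta\}$ we have $w>-\ell$, so the last assertion follows from \eqref{eq:curl3} and \eqref{eq:Psiwall}.

Where $w\ge-\ell$, we have $|X-e_3|\lesssim\jx^{-1}$ and $|\nab X|\lesssim\jx^{-2}$. In the layer $\{-2\ell<w<-\ell\}$ we have $\ell\lesssim|x|\le2$ and $|\Psi_a|\lesssim\ell|x|^{-2}$. This gives $|X|\lesssim|x|^{-1}$ and $|\nab X|\lesssim\ell^{-2}$ there. Elsewhere $X=0$. The two gradient bounds follow. The set $A\coloneq E\cap\{w>-2\ell\}$ has volume $O(\ell)$ by Lemma \ref{lem:tilt}. Therefore
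\[
\int_E|X|^2\lesssim\int_A(1+|x|^{-2})\lesssim|A|^{1/3}\lesssim L^{-2}.
\]

For \eqref{eq:comm} we use \eqref{eq:identity}. Its integrand is $O(a^{-2})$ everywhere, so by Lemma \ref{lem:shell} the region $\{|d|>h\}$ contributes $O(\vep^2a^{-2})$. In the shell $\{|d|\le h\}$ we have $|w|\le3h$ and $X=\curl(w\jx^{-2}\Omega)$. Since $\nab w$ is parallel to $\xi$,
\[
X\cdot\xi=wq,\qquad q\coloneq\xi\cdot\curl(\jx^{-2}\Omega),\qquad|q|\lesssim a^{-2},\quad|\nab q|\lesssim\jx^{-3}.
\]
Moreover, $m\cdot\nab w=2\rho\,m\cdot\xi=-\rho|m|^2$. Hence, in the shell,
\[
|m\cdot\nab(X\cdot\xi)|\lesssim\frac{|m|^2}{a^2}+\frac{h|m|}{\jx^3},\qquad|d|\,|X\cdot n|\le h\big(|wq|+|X||m|\big)\lesssim\frac{h^2}{a^2}+\frac{h|m|}a .
\]
By Cauchy--Schwarz and Lemmas \ref{lem:tilt} and \ref{lem:shell}, the shell contributes $O\big(a^{-2}(\vep^2+h\vep+h^2)\big)$. Since $h=C_0\vep L$, this proves \eqref{eq:comm}.
\end{proof}

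\section{The free-boundary Euler/Navier--Stokes equation}\label{sec:sol}

The energy of a drop is
\[
\Ec(E,u)\coloneq\int_E\Big(\frac12|u|^2+\g x_3\Big)+P(E).
\]
Let $\Vc$ be the separable Banach space, with the $C^1$ norm, of divergence-free $C^1$ fields on $\R^3$ that have a limit at infinity and whose gradient tends to zero there. A \emph{test field} is a map $\phi\in W^{1,1}((0,\infty);\Vc)$ that vanishes for large $t$ and satisfies $\phi_3\ge0$ on $\{x_3=0\}$.

\begin{mydef}\label{def:sol}
Let $E^\circ\subset\{x_3\ge0\}$ be a bounded set of finite perimeter and volume $M$, let $u^\circ\in L^2(E^\circ)$, and put $\Ec^\circ\coloneq\Ec(E^\circ,u^\circ)$. A \emph{dissipative solution} consists of
\begin{itemize}
\item sets $E(t)\subset\{x_3\ge0\}$ of volume $M$, with $\indic_E\in C([0,\infty);L^1)$ and $E(0)=E^\circ$;
\item a velocity $u\in L^\infty_{loc}([0,\infty);L^2)$ and a viscous stress $\tau\in L^2_{loc}([0,\infty);L^2)$, both vanishing outside $E(t)$.
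\end{itemize}
We require that $\p_t\indic_E+\dv u=0$ in distributions on $(0,\infty)\times\R^3$, that
\begin{equation}\label{eq:energy}
\Ec(t)+\frac1{2\nu}\int_0^t\|\tau\|_{L^2}^2\le\Ec^\circ\quad\text{for a.e. }t,\qquad\text{where }\Ec(t)\coloneq\Ec(E(t),u(t)),
\end{equation}
and that every test field satisfies
\begin{multline}\label{eq:mom}
-\int_{E^\circ}u^\circ\cdot\phi(0)\ge\int_0^\infty\Big(\int_{E}\big(u\cdot\p_t\phi+(u\otimes u-\tau):\nab\phi-\g\phi_3\big)\\
-P'(E)[\phi]-3\|\nab\phi\|_\infty\big(\Ec^\circ-\Ec(t)\big)\Big)dt .
\end{multline}
If $\nu=0$, we require $\tau=0$ and omit the dissipation term.
\end{mydef}

A classical solution of \eqref{eq:drop} is a dissipative solution with $\tau=2\nu\nab^{\mathrm{sym}}u$. Indeed, multiplying the equation by $\phi$ gives \eqref{eq:mom} without its last term, and the difference between the two sides is $\int_0^\infty\int_{\p E}\lambda\phi_3\ge0$.

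The last term of \eqref{eq:mom} allows for additional stresses, such as Reynolds stresses or hidden interfaces, that are bounded by the lost energy. Our theorems remain true with any fixed constant in place of $3$. We do not impose a relation between $\tau$ and $u$, because the proofs use only \eqref{eq:energy}. Both choices enlarge the class of solutions to which the theorems apply.

\begin{prop}\label{prop:exist}
Let $\nu,\g\ge0$, and let $E^\circ$ be as above. Let $u^\circ$ be the restriction of a smooth field in $\Vc$ with bounded derivatives of all orders. Then a dissipative solution exists on $[0,\infty)$.
\end{prop}

The proof is in Appendix \ref{sec:app}. Testing the continuity equation with truncations of $|x|^2$ and of $x$ gives, in the usual way,
\begin{equation}\label{eq:moments}
\Big(\int_{E(t)}|x|^2\Big)^{1/2}\le\Big(\int_{E^\circ}|x|^2\Big)^{1/2}+\int_0^t\|u\|_{L^2},\qquad M\dot b=\int_Eu .
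\end{equation}
In particular, $b$ is locally Lipschitz.

\section{Main proof}\label{sec:main}

\subsection{Statement of main result}
We call the data \emph{well-prepared} if $E^\circ\subset B(e_3,2)$ has center of mass $e_3$, and
\[
\int_{E^\circ}u^\circ=-M\vep e_3,\qquad\Df(E^\circ)+\frac12\int_{E^\circ}|u^\circ+\vep e_3|^2\le\frac{\vep^2}L .
\]
The data \eqref{eq:ball} are an example. Recall \eqref{eq:params} and \eqref{eq:ME}, and set $\eta\coloneq\log L/L$.

\begin{thm}\label{thm:main}
There are absolute constants $C,\vep_0>0$ with the following property. Let $0<\vep<\vep_0$, $\g=0$ and $0\le\nu\le\sqrt\vep$. Then every dissipative solution with well-prepared data satisfies, for a.e.\ $t>0$,
\begin{gather}
\big|\dot b(t)+\vep\cos(\min\{\omega t,\pi\})\,e_3\big|\le C\vep\sqrt\eta,\label{eq:mainv}\\
\mathsf H(t)+\frac1{2\nu}\int_0^t\|\tau\|_{L^2}^2\le C\vep^2\sqrt\eta.\label{eq:mainH}
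\end{gather}
The set $\{t>0:\delta(t)>0\}$ is an interval $(0,T_c)$, the limit defining $\mathsf e$ exists, and
\begin{equation}\label{eq:mainT}
|\omega T_c-\pi|+|\mathsf e-1|\le C\sqrt\eta .
\end{equation}
\end{thm}

\subsection{Computation of the impulse of the wall}\label{ssec:impulse}
With Section \ref{sec:ext} in mind, we allow gravity and larger viscosity in this subsection. Fix $\Lambda\ge2\pi$, and assume that $\nu\le\Lambda$ and $\g=\beta\vep\omega$ with $0\le\beta\le\Lambda$. Introduce the rescaled quantities
\[
s\coloneq\omega t,\qquad y(s)\coloneq\frac\omega\vep\delta(t),\qquad v\coloneq\frac{dy}{ds}=\frac{\dot\delta}\vep,\qquad J(s)\coloneq1+\beta s-v(s).
\]
Thus $M\vep J$ is the total impulse delivered by the wall. Let $\Mc$ be the convex cone of functions on $(0,\Lambda)$ that agree a.e.\ with a nonnegative nondecreasing function.

Testing \eqref{eq:mom} with fields that are constant in space gives two facts, valid for all time. The horizontal part of $\dot b$ vanishes, and $J$ is nonnegative and nondecreasing after modification on a null set. Since $2/M<1$, the energy inequality gives
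\begin{equation}\label{eq:Q}
\frac12\int_E|u-\dot b|^2+\Df(E)+\frac1{2\nu}\int_0^t\|\tau\|_{L^2}^2\le\frac M2\vep^2Q^2,\qquad Q\coloneq\big(1+L^{-1}+2\beta y-v^2\big)^{1/2}.
\end{equation}
In particular, the radicand is nonnegative. Since $|y|\le\Lambda\sup|v|$ on $(0,\Lambda)$, it follows that $y,v,Q,J$ are $O(1)$ there. Hence, for a.e.\ $t<\Lambda/\omega$,
\begin{equation}\label{eq:apriori}
\|u\|_{L^2}^2+\Df(E)+\big(\Ec^\circ-\Ec(t)\big)\lesssim\vep^2,\qquad\int_0^t\|\tau\|_{L^2}^2\lesssim\nu\vep^2,\qquad|\delta|\lesssim\vep\sqrt L .
\end{equation}
Together with \eqref{eq:moments}, this shows that the recentered drop
\[
\tilde E(t)\coloneq E(t)-b(t)+e_3\subset\{x_3\ge\delta(t)\}
\]
belongs to $\Ac$ for $t=0$ and for a.e.\ $t<\Lambda/\omega$, with $K$ depending only on $\Lambda$.

Let $\Theta$ be a smooth field that belongs to $\Vc$ together with its first derivatives. All the fields of Section \ref{sec:var} are of this kind. Set
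\[
\mathsf F[\Theta]\coloneq\frac{P'(\tilde E)[\Theta]}{M\vep\omega},\qquad\|\Theta\|_*\coloneq\sup_{E\in\Ac}\Big(\|\Theta\|_{L^2(E)}+\sqrt\nu L^{1/4}\|\nab\Theta\|_{L^2(E)}\Big)+\vep\sqrt L\|\nab\Theta\|_\infty .
\]

\begin{lemma}\label{lem:impulse}
Fix a sign $\pm$ and $c\in\R$. Suppose that $\pm(c-\Theta_3)\ge0$ on $\{x_3=\delta(t)\}$ for all $t<\Lambda/\omega$. Then there is a function $R$ with $|R|\lesssim\|\Theta\|_*$ such that
\[
\pm\Big(cJ-\int_0^s\mathsf F[\Theta]\Big)+R\in\Mc .
\]
\end{lemma}

\begin{proof}
Put $\Phi\coloneq\pm(ce_3-\Theta)$, and evaluate $\Phi$ and $\Theta$ at $x-b(t)+e_3$. For smooth $\psi\ge0$ with compact support in $[0,\Lambda/\omega)$, the product $\psi(t)\Phi$ is a test field. Since $\psi$ is arbitrary, \eqref{eq:mom} says that
\begin{multline*}
\int_{E(t)}u\cdot\Phi-\int_{E^\circ}u^\circ\cdot\Phi+\int_0^t\Big(P'(\tilde E)[\Phi]+\int_E\g\Phi_3\Big)\\
+\int_0^t\Big(\int_E\big(\tau:\nab\Phi-u\cdot((u-\dot b)\cdot\nab)\Phi\big)+3\|\nab\Phi\|_\infty(\Ec^\circ-\Ec)\Big)
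\end{multline*}
agrees a.e.\ with a nonnegative nondecreasing function of $t$.

The constant part of $\Phi$ contributes $\pm cM\vep J$, and the perimeter term is $\mp M\vep\int_0^s\mathsf F[\Theta]$. The remaining terms are estimated by \eqref{eq:apriori} and $t\lesssim\sqrt L$:
\begin{itemize}
\item the corrector $\int_Eu\cdot\Theta$, its initial value and the gravity term are $O(\vep\sup\|\Theta\|_{L^2(\tilde E)})$;
\item the viscous term is $O(\vep\sqrt\nu L^{1/4}\sup\|\nab\Theta\|_{L^2(\tilde E)})$;
\item the last two terms are $O(\vep^2\sqrt L\|\nab\Theta\|_\infty)$.
\end{itemize}
Dividing by $M\vep$ proves the lemma.
\end{proof}

We can now give the rigorous form of \eqref{eq:sandwich}.

\begin{prop}\label{prop:sandwich}
If $\nu\le\sqrt\vep$, there are functions $R_\pm$ with $|R_-|\lesssim L^{-1/2}$ and $|R_+|\lesssim\eta$ such that
\begin{equation}\label{eq:two}
J-\int_0^sy+R_-\in\Mc,\qquad\int_0^sQ-J+R_+\in\Mc .
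\end{equation}
\end{prop}

\begin{proof}
\textbf{The lower bound.} Take $\Theta=Y_a$ with $a=\sqrt\vep$. Then $\Theta_3\le1$, and $\|\Theta\|_*\lesssim L^{-1}$ by \eqref{eq:Ynorm}. Since $k\delta=M\vep\omega y$, Lemma \ref{lem:Y}(ii) gives $\mathsf F[\Theta]\ge y-CL^{-1/2}$. Apply Lemma \ref{lem:impulse} with the sign $+$ and $c=1$.

\textbf{The upper bound.} Take $a=\sqrt\vep L^3$ and $\Theta=Y_a+4X$, with $X$ from Proposition \ref{prop:comm}. Recall that $G=1$ for $r\le a$ and that $G\ge-1$ everywhere. On $\{x_3=\delta\}$ we therefore have
\[
\Theta_3\ge G+\frac{4r^2}{r^2+a^2}-\frac{8|\delta|}{a^2}\ge1-\frac1L .
\]
By \eqref{eq:Ynorm} and \eqref{eq:Xnorm},
\[
\|\Theta\|_*\lesssim L^{-1}+\vep^{1/4}L^{1/4}a^{-1/2}+\vep\sqrt La^{-2}\lesssim L^{-1}.
\]
For this value of $a$ we have $k_a=k(1+O(\eta))$. Lemma \ref{lem:Y}(i), \eqref{eq:comm} and \eqref{eq:Q} give
\[
P'(\tilde E)[\Theta]\le\sqrt{k_aM}\,\vep Q+C\vep L^{-4},
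\]
that is, $\mathsf F[\Theta]\le Q+C\eta$. Apply Lemma \ref{lem:impulse} with the sign $-$ and $c=1-L^{-1}$, and absorb $J/L$ into $R_+$.
\end{proof}

\subsection{Comparison argument}

\begin{lemma}\label{lem:ode}
Let $A\ge1$ and $\alpha>0$. Suppose that $|f|\le A$ and $f-1+\alpha\int_0^s\sqrt{A^2-f^2}\in\Mc$. Then
\[
f(s)\ge A\cos\big(\min\{\alpha s+\arccos(1/A),\pi\}\big)\quad\text{for a.e. }s\in(0,\Lambda).
\]
\end{lemma}

\begin{proof}
We have $f(0+)\ge1$, and $f'\ge-\alpha\sqrt{A^2-f^2}$ in distributions. By concavity and Jensen's inequality, a forward mollification $\tilde f$ of $f$ satisfies the same differential inequality. For $A'>A$, the function $\arccos(\tilde f/A')$ then has derivative at most $\alpha$. Integrate, remove the mollification, and let $A'\downarrow A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\beta=0$ and $\Lambda=2\pi$, so that $J=1-v$. The function $f\coloneq v+R_+$ satisfies $Q^2\le A^2-f^2$ with $A=1+C\eta$. By the second relation in \eqref{eq:two}, Lemma \ref{lem:ode} applies with $\alpha=1$. Since $\arccos(1/A)\lesssim\sqrt\eta$,
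\[
v(s)\ge\cos s-C\sqrt\eta,\qquad y(s)\ge\sin s-C\sqrt\eta\qquad\text{on }(0,\pi).
\]
Inserting the second bound into the first relation in \eqref{eq:two} gives
\[
v(s)\le1-\int_0^sy+CL^{-1/2}\le\cos s+C\sqrt\eta\qquad\text{on }(0,\pi).
\]
For all $s>0$, the function $v$ is nonincreasing and $v^2\le1+L^{-1}$. Hence $|v+1|\lesssim\sqrt\eta$ for $s>\pi$. This proves \eqref{eq:mainv} and the assertions about $\mathsf e$.

The function $y$ is concave with $y(0)=0$. It is within $C\sqrt\eta$ of $\sin s$ on $[0,\pi]$ and of $\pi-s$ on $[\pi,2\pi]$. This proves the assertions about $T_c$.

It remains to prove \eqref{eq:mainH}. We have $\frac k2\delta_+^2=\frac M2\vep^2y_+^2$, and the bounds above give $|Q^2-y_+^2|\lesssim\sqrt\eta$ for all $s>0$. So \eqref{eq:Q} yields
\[
\frac12\int_E|u-\dot b|^2+\Big(\Df(E)-\frac k2\delta_+^2\Big)+\frac1{2\nu}\int_0^t\|\tau\|^2_{L^2}\le C\vep^2\sqrt\eta .
\]
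The parenthesis is nonnegative when $\delta\le0$. When $\delta>0$, we have $s<2\pi$, and the two parts of Lemma \ref{lem:Y} with $a=\sqrt\vep$ give
\[
k\delta-C\vep/L\le\sqrt{2k(1+C/L)\Df(E)} .
\]
Since $\delta\lesssim\vep\sqrt L$, the parenthesis is then at least $-C\vep^2L^{-1/2}$. This proves \eqref{eq:mainH}.
\end{proof}

\section{The regimes $\g\sim\vep\omega$ and $\nu\sim1$}\label{sec:ext}

\subsection{Weak gravity}
For $\beta>0$, let $y_\beta$ solve $y''=\beta-y_+$ with $y(0)=0$ and $y'(0)=1$. Then $y_\beta=\sin s+\beta(1-\cos s)$ up to the time $s_\beta\coloneq\pi+2\arctan\beta$, at which $y_\beta=0$ and $y_\beta'=-1$. A free flight follows, whose highest point is reached at $s_\beta+1/\beta$.

\begin{thm}\label{thm:grav}
Fix $\beta>0$, and let $\g=\beta\vep\omega$ and $0\le\nu\le\sqrt\vep$. As $\vep\to0$, we have $(y,v)\to(y_\beta,y_\beta')$ in $L^\infty(0,s_\beta+1/\beta)$, uniformly over all dissipative solutions with well-prepared data. In particular, $\omega T_c\to\pi+2\arctan\beta$, and the drop leaves with speed $(1+o(1))\vep$.
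\end{thm}

\begin{proof}
Take $\Lambda>\max\{2\pi,\beta,s_\beta+1/\beta\}$, and consider any sequence of solutions with $\vep\to0$. The functions $J$ are monotone and bounded. By Helly's theorem, along a subsequence $J$ and $v$ converge a.e.\ and $y$ converges uniformly. We keep the same letters for the limits, and now put $Q\coloneq(1+2\beta y-v^2)^{1/2}$.

Passing to the limit in \eqref{eq:two} shows that $J$ is Lipschitz, with $J(0)=0$ and
\[
y_+\le J'=\beta-y''\le Q,\qquad(Q^2)'=2y'J' .
\]
Since the limit $J$ is continuous, monotonicity makes the convergence of $v$ uniform on $(0,s_\beta+1/\beta)$. It remains to show that $y=y_\beta$ on this interval.

Let $[0,s_1]$ be the maximal interval on which $y'\ge0$. There $(Q^2)'\le2y'Q$ and $Q(0)=0$, so $Q\le y$. Hence $J'=Q=y$ and $y=y_\beta$ on $[0,s_1]$. It follows that $s_1=s_\beta/2$ and $y(s_1)>\beta$.

Since $y''\le\beta-y<0$ near $s_1$, we have $y'\le0$ on a maximal interval $[s_1,s_2]$ with $s_2>s_1$. On that interval, the nonnegative function $Q^2-y_+^2$ starts at zero and has derivative $2y'(J'-y_+)\le0$. So it vanishes, which gives $J'=y_+$ and $y=y_\beta$ on $[s_1,s_2]$. As $y_\beta'<0$ on $(s_1,s_\beta+1/\beta)$, we conclude that $s_2\ge s_\beta+1/\beta$.
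\end{proof}

\subsection{Fixed viscosity}
The restriction $\nu\le\sqrt\vep$ was needed because $\nab X$ is large in $L^2(E)$. For fixed $\nu$, we replace $X$ by a field that vanishes on almost all of the drop. It has a larger gradient and only localizes the force to the scale $\vep^{1/3}$, which is the source of the constant below.

\begin{thm}\label{thm:visc}
Fix $\nu\ge0$ and let $\g=0$. As $\vep\to0$, uniformly over all dissipative solutions with well-prepared data,
\[
\sqrt{2/3}-o(1)\le\mathsf e\le1+o(1),\qquad\sqrt{2/3}-o(1)\le\frac{\omega T_c}\pi\le1+o(1).
\]
\end{thm}

\begin{proof}
Take $\Lambda=\max\{2\pi,\nu\}$. By \eqref{eq:Ynorm}, $\|Y_a\|_*\lesssim L^{-1/4}$ for every admissible $a$. So the first relation in \eqref{eq:two} still holds, with $|R_-|\lesssim L^{-1/4}$.

For the upper bound, take $a=\vep^{1/3}L$. Fix a smooth nondecreasing function $\tilde\gamma$, equal to zero on $(-\infty,\frac18]$ and to one on $[\frac14,\infty)$, and set $\tilde X\coloneq\curl(\tilde\gamma(\Psi_a)\Omega)$. By \eqref{eq:curl3} and \eqref{eq:Psiwall}, on $\{x_3=\delta\}$ we have $\tilde X_3\ge0$, with $\tilde X_3=1$ for $r\ge a$. Hence $\Theta\coloneq Y_a+2\tilde X$ satisfies $\Theta_3\ge1$ there.

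The field $\tilde X$ equals $e_3$ for $|x|\ge3$, and it satisfies $|\tilde X|\lesssim a^{-1}$ and $|\nab\tilde X|\lesssim a^{-3}$. It is supported in $\{w\ge a^2/8\}\subset\{d>h\}$. By \eqref{eq:shell}, for $E\in\Ac$,
\[
|P'(E)[\tilde X]|\lesssim\vep^2a^{-3}=\vep L^{-3},\qquad\|\tilde X\|_*\lesssim\vep a^{-1}+\vep\sqrt La^{-3}\lesssim L^{-5/2}.
\]
Now $k_a=\alpha^2k(1+o(1))$ with $\alpha\coloneq\sqrt{3/2}$. Lemmas \ref{lem:Y}(i) and \ref{lem:impulse} give $\alpha\int_0^sQ-J+R_+\in\Mc$ with $R_+=o(1)$.

As in the previous proof, every limit point $y$ is $C^{1,1}$ and satisfies
\[
y_+\le-y''\le\alpha\sqrt{1-(y')^2},\qquad y(0)=0,\quad y'(0)=1 .
\]
By Lemma \ref{lem:ode}, $y\ge\alpha^{-1}\sin(\alpha s)$ on $[0,\pi/\alpha]$. Also, $y(\pi)=\int_0^\pi(y''+y)\sin s\,ds\le0$. So the first positive zero $s_c$ of $y$ lies in $[\pi/\alpha,\pi]$, and $\max y\ge1/\alpha$.

Between the maximum and $s_c$ we have $y'\le0$, and therefore $(y^2+(y')^2)'=2y'(y+y'')\ge0$. Hence $y'(s_c)\le-1/\alpha$. Before the limit, $v$ is nonincreasing for all time and $v^2\le1+L^{-1}$. The bounds on $\mathsf e$ and $T_c$ follow.
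\end{proof}

\appendix
\section{Construction of dissipative solutions}\label{sec:app}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
\textbf{Approximation.} Choose linearly independent fields in $\Vc$, smooth with bounded derivatives, whose span is dense. Let $V_j$ be the span of the first $j$ of them, and arrange that $e_3,u^\circ\in V_2$. Let $\langle\cdot,\cdot\rangle$ be the inner product that makes them orthonormal. We replace the wall by the potential $W_j\coloneq\frac j2\min\{x_3,0\}^2$.

For $j\ge2$ we look for $u_j(t)\in V_j$ with $u_j(0)=u^\circ$. Let $\Xi_j$ be its flow, and put $E_j\coloneq\Xi_j(E^\circ)$ and $\tau_j\coloneq2\nu\indic_{E_j}\nab^{\mathrm{sym}}u_j$. We require that, for all $\phi\in V_j$,
\begin{equation}\label{eq:galerkin}
\int_{E_j}(\p_tu_j+u_j\cdot\nab u_j)\cdot\phi+\frac1j\langle\p_tu_j,\phi\rangle=-P'(E_j)[\phi]-\int_{E_j}\big(\tau_j:\nab\phi+(\g+\p_3W_j)\phi_3\big).
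\end{equation}
Pulled back to $E^\circ$, this is an ordinary differential equation for $(\Xi_j-\mathrm{id},u_j)$ in $C^1_b\times V_j$. Its mass matrix is positive definite, and its right side is locally Lipschitz near diffeomorphisms. Taking $\phi=u_j$ gives
\begin{equation}\label{eq:galen}
\Ec(E_j,u_j)+\int_{E_j}W_j+\frac1{2j}\langle u_j,u_j\rangle+\frac1{2\nu}\int_0^t\|\tau_j\|_{L^2}^2=\Ec^\circ+O(j^{-1}).
\end{equation}
Since $\g x_3+\frac12W_j\ge-\g^2/j$, the kinetic energy, the perimeter and the last three terms on the left are bounded uniformly in $t$ and $j$. In particular, $u_j$ is bounded in $V_j$ for each $j$, so the solution is global.

\smallskip
\textbf{Compactness.} The functions $\indic_{E_j}$ are bounded in $BV$. They are uniformly Lipschitz in time with values in $H^{-1}$, by the continuity equation, and their second moments are locally bounded as in \eqref{eq:moments}. Along a subsequence, $\indic_{E_j}\to\indic_E$ in $C_{loc}([0,\infty);L^1)$ and the first moments converge. The bound on $\int_{E_j}W_j$ gives $E(t)\subset\{x_3\ge0\}$.

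We may also assume that $\indic_{E_j}u_j\rightharpoonup u$ and $\tau_j\rightharpoonup\tau$ weakly in $L^2_{loc}([0,\infty);L^2)$. The limits vanish outside $E(t)$. The continuity equation passes to the limit, and \eqref{eq:energy} follows from \eqref{eq:galen} by lower semicontinuity.

\smallskip
\textbf{The momentum inequality.} Let $\phi$ be a test field that is $C^1$ in time with values in some $V_i$, and put $A(t)\coloneq\|\nab\phi(t)\|_\infty$. Insert $\phi$ into \eqref{eq:galerkin} and integrate by parts in time. The terms containing $\langle\cdot,\cdot\rangle$ are $O(j^{-1/2})$ by \eqref{eq:galen}. To the resulting identity we add the time integral of
\[
3A\Big(\Ec(E_j,u_j)+\int_{E_j}W_j-\Ec^\circ\Big)\le O(j^{-1}).
\]
All terms then converge, except possibly the time integrals of
\[
\int_{E_j}\big(u_j\otimes u_j:\nab\phi+\tfrac32A|u_j|^2\big),\qquad\int_{\p^*E_j}\big(n\cdot(n\cdot\nab)\phi+3A\big),\qquad\int_{E_j}\big(3AW_j-\phi_3\p_3W_j\big).
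\]
The first is a nonnegative quadratic form in $\indic_{E_j}u_j$, so it is weakly lower semicontinuous.

For the second, consider the nonnegative one-homogeneous function $z\mapsto z\cdot(z\cdot\nab)\phi/|z|+3A|z|$. At a unit vector $n$, its second derivative in a unit direction $e\perp n$ is $2e\cdot(e\cdot\nab)\phi-n\cdot(n\cdot\nab)\phi+3A\ge0$. It is therefore convex, and Reshetnyak's lower semicontinuity theorem \cite[Theorem 2.38]{AFP} and Fatou's lemma apply.

The third is nonnegative. Indeed, for $x_3<0$ we have $\phi_3\ge-A|x_3|$, and hence $-\phi_3\p_3W_j\ge-2AW_j$.

Taking the lower limit gives \eqref{eq:mom} for $\phi$. A general test field is a limit in $W^{1,1}((0,\infty);\Vc)$ of fields of this type with supports in a fixed time interval; the sign condition on the wall is restored by adding a small multiple of $e_3$ times a cutoff in time. Both sides of \eqref{eq:mom} are continuous under this convergence, which completes the proof.
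\end{proof}

\begin{thebibliography}{OCRQC03}

\bibitem[Abe07]{Abe} H. Abels, \emph{On generalized solutions of two-phase flows for viscous incompressible fluids}, Interfaces Free Bound. 9 (2007), 31--65.

\bibitem[AFP00]{AFP} L. Ambrosio, N. Fusco, and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem[AK26]{AK} I. Argatov and V. Kocherbitov, \emph{Liquid Hertz impact: low-Weber non-wetting drop dynamics}, EPL 153 (2026), 33001.

\bibitem[BCGM15]{BCGM} J. Barr\'e, D. Chiron, T. Goudon, and N. Masmoudi, \emph{From Vlasov--Poisson and Vlasov--Poisson--Fokker--Planck systems to incompressible Euler equations: the case with finite charge}, J. \'Ec. polytech. Math. 2 (2015), 247--296.

\bibitem[CCQR12]{CCQR} F. Chevy, A. Chepelianskii, D. Qu\'er\'e, and E. Rapha\"el, \emph{Liquid Hertz contact: softness of weakly deformed drops on non-wetting substrates}, EPL 100 (2012), 54002.

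\bibitem[\v CGK22]{CGK} A. \v Ce\v s\'ik, G. Gravina, and M. Kampschulte, \emph{Inertial evolution of non-linear viscoelastic solids in the face of (self-)collision}, arXiv:2212.00705.

\bibitem[CS07]{CS} D. Coutand and S. Shkoller, \emph{Well-posedness of the free-surface incompressible Euler equations with or without surface tension}, J. Amer. Math. Soc. 20 (2007), 829--930.

\bibitem[DE15]{DE} M. M. Disconzi and D. G. Ebin, \emph{The free boundary Euler equations with large surface tension}, arXiv:1506.02094.

\bibitem[EL22]{EL} T. Eiter and R. Lasarzik, \emph{Existence of energy-variational solutions to hyperbolic conservation laws}, arXiv:2211.12307.

\bibitem[FH20]{FH} J. Fischer and S. Hensel, \emph{Weak--strong uniqueness for the Navier--Stokes equation for two fluids with surface tension}, Arch. Ration. Mech. Anal. 236 (2020), 967--1087.

\bibitem[FJ14]{FJ} N. Fusco and V. Julin, \emph{A strong form of the quantitative isoperimetric inequality}, Calc. Var. Partial Differential Equations 50 (2014), 925--937.

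\bibitem[GAC$^+$25]{Gab} C. T. Gabbard, E. A. Ag\"uero, R. Cimpeanu, K. Kuehr, E. Silver, J.-W. Barotta, C. A. Galeano-Rios, and D. M. Harris, \emph{Drop rebound at low Weber number}, arXiv:2505.00902.

\bibitem[GK02]{GK} A. Gopinath and D. L. Koch, \emph{Collision and rebound of small droplets in an incompressible continuum gas}, J. Fluid Mech. 454 (2002), 145--201.

\bibitem[Gop05]{Gop} A. Gopinath, \emph{Droplet rebound from rigid or strongly hydrophobic surfaces}, arXiv:physics/0510256.

\bibitem[GSST20]{GSST} G. Gravina, S. Schwarzacher, O. Sou\v cek, and K. T\r uma, \emph{Contactless rebound of elastic bodies in a viscous incompressible fluid}, arXiv:2011.01932.

\bibitem[JS15]{JS} R. L. Jerrard and D. Smets, \emph{On the motion of a curve by its binormal curvature}, J. Eur. Math. Soc. 17 (2015), 1487--1515.

\bibitem[Las21]{Las} R. Lasarzik, \emph{On the existence of weak solutions in the context of multidimensional incompressible fluid dynamics}, arXiv:2104.09901.

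\bibitem[MB12]{MB} J. Mol\'a\v cek and J. W. M. Bush, \emph{A quasi-static model of drop impact}, Phys. Fluids 24 (2012), 127103.

\bibitem[MW93]{MW} D. C. Morse and T. A. Witten, \emph{Droplet elasticity in weakly compressed emulsions}, Europhys. Lett. 22 (1993), 549--555.

\bibitem[OCRQC03]{OCRQC} K. Okumura, F. Chevy, D. Richard, D. Qu\'er\'e, and C. Clanet, \emph{Water spring: a model for bouncing drops}, Europhys. Lett. 62 (2003), 237--243.

\bibitem[RCQ02]{RCQ} D. Richard, C. Clanet, and D. Qu\'er\'e, \emph{Contact time of a bouncing drop}, Nature 417 (2002), 811.

\bibitem[RS24]{RS} M. Rosenzweig and S. Serfaty, \emph{The Lake equation as a supercritical mean-field limit}, arXiv preprint, 2024.

\bibitem[Ser20]{Ser} S. Serfaty, \emph{Mean field limit for Coulomb-type flows} (with an appendix by M. Duerinckx and S. Serfaty), Duke Math. J. 169 (2020), 2887--2935.

\end{thebibliography}
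\end{document}
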